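\documentclass[12pt]{iopart}

\usepackage{iopams}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent\textit{#1.}\ }{\hfill$\square$\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Large deviations of overlap of directed polymers]{Large deviations of overlap and weak replica symmetry breaking of $(d+1)$-dimensional directed polymers in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $k$ replicas of a lattice directed polymer in a common Gaussian potential, in any dimension and at any positive temperature.
We prove that their overlap matrix obeys a large deviation principle, and that the rate function vanishes exactly on $q_*$ times the convex hull of the partition matrices, where $q_*$ is determined by the free energy of one polymer.
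For two replicas, overlaps above $q_*$ are therefore exponentially rare, whereas those in $[0,q_*]$ cost no extensive free energy, and the overlap jumps from $0$ to $q_*$ when a contact interaction changes sign.
This establishes weak replica symmetry breaking in the whole localized phase, which in $2+1$ dimensions covers all temperatures.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
A directed polymer in a random medium is a path that balances its entropy against the energy it collects from a quenched potential \cite{HalZha1995}.
It is a standard testing ground for spin glass theory \cite{MPV1987}.
The order parameter is the overlap $q$, the fraction of time that two replicas in the same potential spend at the same site.
On a tree, its distribution $P(q)$ has two peaks at low temperature, which is one-step replica symmetry breaking (RSB) \cite{DerSpo1988}.
A different scenario is expected in finite dimensions.
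According to the replica calculation of Parisi \cite{Par1990} and the simulations of M\'ezard \cite{Mez1990} in $1+1$ dimensions, a single state dominates, and yet an arbitrarily weak repulsion separates two replicas.
This is called weak RSB.
Interacting replicas in higher dimensions were studied by the renormalization group in \cite{Muk1994}.
For the $(2+1)$-dimensional lattice model with Gaussian disorder, Ueda \cite{Ued2018} sampled $P(q)$ numerically and concluded that it tends to a single peak at a nonzero value.

Rigorous work has concentrated on showing that the overlap does not vanish.
For Gaussian disorder, its mean is given by a derivative of the free energy \cite{CarHu2002}.
Localization of paths was proved under various hypotheses in \cite{ComCra2013,Cha2019,BatCha2020,Bat2021}.
Recently Li, Sun, Wei and Zhang \cite{LSWZ2026} showed that the thermal average of $q$ is bounded away from zero in probability throughout the strong disorder phase.
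These results do not tell how many peaks $P(q)$ has, or how the overlap responds to a weak coupling between replicas, which is the thermodynamic test of RSB \cite{ParVir1989}.
The limit of $P(q)$ would not answer the second question either.
For example, in the random energy model \cite{Der1981} at its critical temperature $P(q)$ tends to $\delta(q)$, but any attraction drives the overlap to $1$.
One needs to know which overlaps can be realized without an extensive cost in free energy.

Here we determine these overlaps exactly, for any number of replicas, in every dimension and at every temperature (Theorem \ref{thm:main}).
For two replicas they form the interval $[0,q_*]$, where $q_*=1-f'(\beta-)/\beta$ and $f$ is the limiting log-partition function per unit length.
For $k$ replicas they form an explicit polytope, and we obtain the free energy to first order in arbitrary attractive and repulsive contact interactions.
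The absence of ordinary RSB observed in \cite{Ued2018} follows from the same estimates (Corollary \ref{cor:RS}).

Section \ref{sec:model} defines the model.
Section \ref{sec:method} introduces coupled replicas and proves three lemmas about them.
The theorem and its consequences are stated and proved in section \ref{sec:results}, and section \ref{sec:conclusion} discusses what remains to be done.

\section{Model}
\label{sec:model}
Let $d\geq1$, and let $p$ be a symmetric probability distribution on $\mathbb{Z}^d$, supported in $[-R,R]^d$, with $p(0)<1$.
Let $\omega(j,x)$, $j\geq1$, $x\in\mathbb{Z}^d$, be independent standard Gaussian variables.
At inverse temperature $\beta>0$, a path $[x]=(x_0,\ldots,x_t)$ with $x_0=0$ has probability $W[x]/Z_t$, where
\begin{equation}
W[x]=\prod_{j=1}^t p(x_j-x_{j-1})\,e^{\beta\omega(j,x_j)},\qquad Z_t=\sum_{[x]}W[x].
\end{equation}
Only paths of positive weight are considered.
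The model of \cite{Ued2018}, on the infinite lattice, has $d=2$, $p(0)=1/(1+4\gamma)$ and $p(e)=\gamma/(1+4\gamma)$ for the four unit vectors $e$, and its potential has variance $A=\beta^2$.
We write $\langle\cdots\rangle$ for the thermal average over independent replicas, and $\E$ for the average over all randomness present, including the disorder.

The limit $f(\beta)=\lim_{t\to\infty}t^{-1}\log Z_t$ exists almost surely and in mean (see \cite{CSY2003}, or the case $k=1$ of the proof of Lemma \ref{lem:ldp}).
It is convex and at most $\beta^2/2$.
Its one-sided derivatives define
\begin{equation}
q_*=1-\frac{f'(\beta-)}{\beta},\qquad \underline{q}=1-\frac{f'(\beta+)}{\beta}.
\end{equation}
We have $\underline{q}\leq q_*$, with equality for all but countably many $\beta$.

The localized phase is the set of $\beta$ with $f(\beta)<\beta^2/2$.
Junk and Lacoin \cite[section 2.3]{JunLac2025} proved, for a class of models containing ours, that this inequality holds for all $\beta>0$ if the difference of two independent $p$-walks is recurrent.
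Thus every temperature is in the localized phase when $d\leq2$.

\section{Method}
\label{sec:method}
Let $Y=([x^{(1)}],\ldots,[x^{(k)}])$ be a $k$-tuple of paths, $Y_j$ its positions at time $j$, and $W(Y)$ the product of the $k$ weights.
The overlap matrix $Q=(q_{ab})_{a<b}$ is given by
\begin{equation}
q_{ab}=\frac1t\sum_{j=1}^t\mathbf{1}\{x^{(a)}_j=x^{(b)}_j\}.
\end{equation}
We put $q=q_{12}$, and $P(q)$ is its disorder-averaged distribution.
For real couplings $J=(J_{ab})_{a<b}$, let $J\cdot Q=\sum_{a<b}J_{ab}q_{ab}$ and $|J|=\sum_{a<b}|J_{ab}|$.
The \emph{coupled system} has weights $W(Y)e^{tJ\cdot Q}$, and its excess free energy is
\begin{equation}
\Lambda_k(J)=\lim_{t\to\infty}\frac1t\,\E\log\langle e^{tJ\cdot Q}\rangle .
\label{eq:Lambda}
\end{equation}

Let $U$ be the logarithm of the total coupled weight of a nonempty deterministic set of $k$-tuples.
It is a $\beta k\sqrt t$-Lipschitz function of $\omega$, so Gaussian concentration \cite[Theorem 5.5]{BLM2013} gives
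\begin{equation}
\E e^{s(U-\E U)}\leq e^{s^2\beta^2k^2t/2}\qquad(s\in\mathbb{R}).
\label{eq:conc}
\end{equation}
For $n$ such variables, the usual bound on the maximum then yields
\begin{equation}
\E\log\sum_{i=1}^n e^{U_i}\leq\max_i\E U_i+\beta k\sqrt{2t\log n}+\log n .
\label{eq:max}
\end{equation}

First, we establish the large deviation principle by a superadditivity argument.
Let $Z^J_L(y,y')$ be the total coupled weight of the $k$-tuples going from positions $y$ to positions $y'$ in $L$ steps.
For a single path we omit $J$.

\begin{lemma}
\label{lem:ldp}
There is a deterministic, convex, lower semicontinuous function $I_k:[0,1]^{k(k-1)/2}\to[0,\infty]$ such that, for almost every $\omega$, the thermal law of $Q$ satisfies the large deviation principle with speed $t$ and rate function $I_k$.
The limit (\ref{eq:Lambda}) exists and equals $\max_Q\,(J\cdot Q-I_k(Q))$.
If $y$ can be reached from the origin, then
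\begin{equation}
\E\log Z^J_L(y,y')\leq L\,(kf+\Lambda_k(J))+|J|,
\label{eq:block}
\end{equation}
where $\Lambda_1=0$.
Moreover, $L^{-1}\E\log Z_L(0,0)\to f$ along even $L$.
\end{lemma}

\begin{pf}
Consider a set of $k$-tuples of length $L$ with fixed initial and final positions.
Its time reversal has the same expected uncoupled log-weight, because $p$ is symmetric and the potential at the final sites adds a term of mean zero.
Reversal changes the number of contacts of each pair by at most one.
We call the set followed by its reversal a loop.
Expected log-weights add when loops are concatenated.

Let $Z_t(Q,\delta)$ be the total uncoupled weight of the tuples whose overlap matrix is within $\delta$ of $Q$ in the maximum norm.
Put
\[
s^+(Q)=\lim_{\delta\downarrow0}\limsup_{t\to\infty}t^{-1}\E\log Z_t(Q,\delta),
\]
and define $s^-$ in the same way with $\liminf$.
Take $Q_1,Q_2$ at which $s^+$ is finite, $\lambda\in[0,1]$ and $\delta>0$.
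There are only polynomially many final positions.
By (\ref{eq:max}), for $i=1,2$ we can therefore find $L_i>1/\delta$ and one final position whose contribution to $Z_{L_i}(Q_i,\delta)$ has expected logarithm at least $L_i(s^+(Q_i)-\delta)$.
Concatenate $\lfloor\lambda t/2L_1\rfloor$ loops of the first kind, $\lfloor(1-\lambda)t/2L_2\rfloor$ loops of the second kind, and a fixed remainder of bounded length.
For large $t$ the overlap matrix is within $3\delta$ of $\lambda Q_1+(1-\lambda)Q_2$.
Hence
\[
s^-(\lambda Q_1+(1-\lambda)Q_2)\geq\lambda s^+(Q_1)+(1-\lambda)s^+(Q_2).
\]
So $s^-=s^+$, and this function is concave.
It is upper semicontinuous by construction.
Set $I_k=kf-s^+$.

By (\ref{eq:conc}) and the Borel--Cantelli lemma, the expectations in the definition of $s^\pm$ can almost surely be dropped, simultaneously for all rational $Q$ and $\delta$.
On a compact space, equality of the upper and lower rates for shrinking balls implies the large deviation principle, and Varadhan's lemma gives the formula for $\Lambda_k$ \cite[Theorems 4.1.11 and 4.3.1]{DemZei1998}.

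For (\ref{eq:block}), go to $y$ and repeat the loop $y\to y'\to y$.
This shows that $2L(kf+\Lambda_k(J))\geq2\E\log Z^J_L(y,y')-|J|$.
Finally, $\E\log Z_{2L}(0,0)\geq2\max_x\E\log Z_L(0,x)=2Lf-o(L)$ by (\ref{eq:max}), and (\ref{eq:block}) gives the opposite bound.
\end{pf}

Next, we prove the central estimate: pinning the polymers at distant times hardly changes their local distribution, uniformly in the length and in the couplings.

We regard $\omega$ as a Euclidean vector indexed by the finitely many accessible sites, with Gaussian density $g(\omega)$.
Let $\phi_j(Y)$ be the sum of the unit vectors of the $k$ sites $(j,x^{(a)}_j)$, and let $\phi=\sum_j\phi_j$.
The $\phi_j$ are orthogonal, and $|\phi_j|\leq k$.
In the coupled system, $(\omega,Y)$ has density
\begin{equation}
\varrho(\omega,Y)=g(\omega)\,W_0(Y)\,e^{\beta\omega\cdot\phi(Y)}/\mathcal{Z}(\omega),
\end{equation}
where $W_0$ contains the step weights and the couplings, and $\mathcal{Z}$ is the partition function.
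Put $m_j=\E[\phi_j\,|\,\omega]$ and $m=\sum_jm_j$.
The derivative of $\log\varrho(\cdot,Y)$ in the direction $\phi_j(Y)$ is
\begin{equation}
\xi_j=-\omega\cdot\phi_j+\beta|\phi_j|^2-\beta\,\phi_j\cdot m_j .
\label{eq:score}
\end{equation}
For deterministic numbers $\eta_j$, let $\psi=\sum_j\eta_j\phi_j$ and $S=\sum_j\eta_j\xi_j$.
For each fixed $Y$, the first and second derivatives of $\varrho$ along $\psi$ integrate to zero in $\omega$.
Therefore
\begin{eqnarray}
\E[\omega\cdot\phi_j]=\beta\,\E[\,|\phi_j|^2-|m_j|^2]=\beta\,\E|\phi_j-m_j|^2,\label{eq:ibp}\\
\E S^2=\E|\psi|^2+\beta^2\,\E[(\psi\cdot(\phi'-m))^2],\label{eq:fisher}
\end{eqnarray}
where $\phi'$ belongs to an independent copy of $Y$ in the same potential.
Equation (\ref{eq:ibp}) is the usual Gaussian integration by parts \cite{CarHu2002}, and (\ref{eq:fisher}) shows that $\E\xi_j^2\leq k^2+\beta^2k^4$.
Integrating the first derivative gives $\sum_Y\int|\varrho(\omega+s\psi,Y)-\varrho(\omega,Y)|\,\rmd\omega\leq s\,\E|S|$.
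Thus, for bounded $\Theta$ and $0\leq s\leq1$,
\begin{equation}
|\E\Theta(\omega-s\psi,Y)-\E\Theta(\omega,Y)|\leq\sup|\Theta|\;\E|S| .
\label{eq:tv}
\end{equation}

For a time interval $B=[u,u']$ containing $j$, define
\[
m^B_j=\E[\phi_j\,|\,\omega,Y_u,Y_{u'}],\qquad D^B_j=\E|m^B_j-m_j|^2=\E|m^B_j|^2-\E|m_j|^2 .
\]
Given $\omega$, the sequence $(Y_j)$ is a Markov chain.
So $m^B_j$ is unchanged if we also condition on all positions outside $B$.
By Jensen's inequality, $D^B_j$ can only decrease when $B$ is enlarged.

\begin{lemma}
\label{lem:pin}
There is $C=C(d,R,k,\beta)$ such that, for all $t$, all $J$ and all integers $N\geq1$, with $r=2^{2^{2N+1}}$,
\[
\frac1t\sum_{2r<j\leq t-2r}D^{[j-r,j+r]}_j\leq CN^{-1/4}.
\]
\end{lemma}

The idea is to lower $\omega$ along the sampled paths after a time $u$ and to raise it before $u$, with a profile proportional to $1/(j-u)$.
As in arguments of Mermin--Wagner type \cite{McBSpe1977}, spreading the deformation over many scales makes it cheap.
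Its total size on one side nevertheless exceeds the entropy of the pinned positions.

\begin{pf}
We may assume $t>4r$.

\emph{Step 1: choice of the profile.}
Let $n_i=2^{2^i}$, and let $K_i(v)=1/v$ for integers $v$ with $n_i<|v|\leq n_{i+1}$, and $K_i(v)=0$ otherwise.
For $0<\theta\leq\pi$ the Fourier transforms satisfy
\begin{equation}
\sum_{i\geq0}|\widehat K_i(\theta)|=2\sum_{i\geq0}\Big|\sum_{n_i<v\leq n_{i+1}}\frac{\sin v\theta}{v}\Big|\leq2(1+3\pi).
\label{eq:fourier}
\end{equation}
Indeed, the terms with $v\leq1/\theta$ have total absolute value at most $1$.
By summation by parts, a sum over consecutive $v\geq v_0$ is at most $\pi/(v_0\theta)$ in absolute value.
So the rest of the range containing $1/\theta$ contributes at most $\pi$, and the later ranges contribute at most $2\pi$ in total.

By (\ref{eq:fourier}) and Parseval's identity,
\[
\sum_i\sum_{u\in\mathbb{Z}}\E\Big(\sum_{j=1}^tK_i(j-u)\xi_j\Big)^2\leq C\sum_{j=1}^t\E\xi_j^2\leq Ct .
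\]
Fix $i\in\{N+1,\ldots,2N\}$ whose term is at most $Ct/N$.
Put $n=n_i$, $\ell=n^2\leq r$ and $c=N^{1/4}$.
For $\ell<u\leq t-\ell$, let
\[
\psi_u=c\sum_jK_i(j-u)\phi_j,\qquad S_u=c\sum_jK_i(j-u)\xi_j .
\]
In the rest of the proof, $v$ runs over $n<v\leq\ell$.
The Cauchy--Schwarz inequality and $n\geq16$ give
\begin{equation}
\sum_u\E|S_u|\leq\frac{Cct}{\sqrt N},\qquad w:=\sum_v\frac cv\geq\frac c4\log\ell .
\label{eq:profile}
\end{equation}

\emph{Step 2: upper bound on the change of a block free energy.}
Let $B_u=[u,u+\ell]$, and let $G_u(\omega,Y)$ be the logarithm of the coupled partition function from $Y_u$ at time $u$ to $Y_{u+\ell}$ at time $u+\ell$.
It involves the potential only at times in $(u,u+\ell]$.
Hence
\[
\Delta_u:=G_u(\omega-\psi_u,Y)-G_u(\omega,Y)=-\beta\int_0^1\Theta_u(\omega-s\psi_u,Y)\,\rmd s,
\]
where $\Theta_u=\sum_v(c/v)\,\phi_{u+v}\cdot m^{B_u}_{u+v}$ takes values in $[0,k^2w]$.
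By (\ref{eq:tv}),
\begin{equation}
\E\Delta_u\leq-\beta\sum_v\frac cv\,\E|m^{B_u}_{u+v}|^2+\beta k^2w\,\E|S_u| .
\label{eq:upper}
\end{equation}

\emph{Step 3: lower bound.}
Let $T$ consist of the $u\in(\ell,t-\ell]$ in one residue class modulo $\ell$.
Let $X=X(Y)$ be the list of positions at the endpoints of the blocks $B_u$, $u\in T$.
The number $\mathcal{N}$ of possible lists satisfies
\begin{equation}
\log\mathcal{N}\leq(t/\ell)\,kd\log(4R\ell+1).
\label{eq:count}
\end{equation}
Let $\mathcal{Z}(X;\omega)$ be the partition function restricted to the list $X$, and put $\Psi=\sum_{u\in T}\sum_v(c/v)\phi_{u+v}$.
The restricted partition function factorizes over blocks and is at most $\mathcal{Z}(\omega)$, so
\begin{equation}
\sum_{u\in T}\Delta_u=\log\frac{\mathcal{Z}(X;\omega-\Psi)}{\mathcal{Z}(X;\omega)}\geq\log\frac{\mathcal{Z}(X;\omega-\Psi)}{\mathcal{Z}(\omega)} .
\label{eq:factor}
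\end{equation}
Substituting $\omega'=\omega-\Psi(Y)$ for each fixed $Y$, we find
\begin{eqnarray*}
\E\left[e^{\omega\cdot\Psi-|\Psi|^2/2-\beta\phi\cdot\Psi}\,\frac{\mathcal{Z}(\omega)}{\mathcal{Z}(X;\omega-\Psi)}\right]\\
\qquad=\int g(\omega')\sum_Y\frac{W_0(Y)\,e^{\beta\omega'\cdot\phi(Y)}}{\mathcal{Z}(X(Y);\omega')}\,\rmd\omega'=\mathcal{N}.
\end{eqnarray*}
We apply Jensen's inequality to this identity, and use (\ref{eq:factor}), (\ref{eq:ibp}) and $|\Psi|^2\leq|T|k^2c^2/n$.
The result is
\begin{equation}
\sum_{u\in T}\E\Delta_u\geq-\beta\sum_{u\in T}\sum_v\frac cv\,\E|m_{u+v}|^2-\frac{|T|k^2c^2}{2n}-\log\mathcal{N}.
\label{eq:lower}
\end{equation}

\emph{Step 4: comparison.}
Combining (\ref{eq:upper}) with (\ref{eq:lower}) and summing over the $\ell$ residue classes, we obtain
\[
\fl\beta\sum_u\sum_v\frac cv\,D^{B_u}_{u+v}\leq\beta k^2w\sum_u\E|S_u|+\frac{tk^2c^2}{2n}+tkd\log(4R\ell+1).
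\]
If $2r<j\leq t-2r$, then for every $v$ the time $u=j-v$ lies in $(\ell,t-\ell]$, and $B_u\subset[j-r,j+r]$.
So the left side is at least $\beta w\sum_jD_j^{[j-r,j+r]}$, summed over these $j$.
Dividing by $\beta wt$ and using (\ref{eq:profile}) gives the bound $C(c/\sqrt N+c/n+1/c)$.
Since $c=N^{1/4}$ and $n\geq N$, the lemma follows.
\end{pf}

Finally, we reduce $k$ replicas to two.
For a partition $\pi$ of $\{1,\ldots,k\}$, let $Q^\pi_{ab}$ be $1$ if $a$ and $b$ are in the same class, and $0$ otherwise.
The convex hull $\Pi_k$ of these partition matrices is the clique partitioning polytope \cite{GroWak1990}.
Its support function is
\begin{equation}
J_*=\max_\pi J\cdot Q^\pi\geq0 .
\end{equation}
The reduction uses the classical device of exchanging paths where they meet \cite{KarMcG1959}.

\begin{lemma}
\label{lem:swap}
For every $J$ and every $\lambda>0$,
\[
\limsup_{\eps\downarrow0}\frac{\Lambda_k(\eps J)}{\eps}\leq J_*\,\frac{\Lambda_2(\lambda)}{\lambda}.
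\]
\end{lemma}

\begin{pf}
\emph{Step 1: random relabelling.}
Given $Y$, let $H_j$ be the group of permutations $h$ of the replicas with $x_j^{(h(a))}=x_j^{(a)}$ for all $a$.
Permuting the parts of the paths after time $j$ by $h\in H_j$ is a weight-preserving bijection among tuples with given $Y_j$.
Doing so with a uniformly chosen element, successively for $j=1,\ldots,t$, therefore preserves the uncoupled thermal measure.
The new $a$th path is at $x_j^{(\sigma_j(a))}$ at time $j$, where $\sigma_0$ is the identity, $\sigma_j=h_j\sigma_{j-1}$, and the $h_j$ are independent and uniform in $H_j$.
Writing $\mathrm{E}_\sigma$ for the average over this chain, we have
\begin{equation}
\langle e^{\eps tJ\cdot Q}\rangle=\Big\langle\mathrm{E}_\sigma\exp\Big(\eps\sum_jV_j(\sigma_j)\Big)\Big\rangle,
\label{eq:relabel}
\end{equation}
where $V_j(\sigma)=\sum_{a<b}J_{ab}\mathbf{1}\{x_j^{(\sigma(a))}=x_j^{(\sigma(b))}\}$ and $|V_j|\leq|J|$.

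\emph{Step 2: replicas that meet become exchangeable.}
Let $t$ be a multiple of $ML$.
Divide time into stretches, each made of $M$ blocks of length $L$.
For a block $B$, let $n_B$ be the largest number of contacts made by one pair of paths of $Y$ in $B$.
Fix $Y$, a stretch, and the value of $\sigma$ just before the stretch.
The law $\nu_j$ of $\sigma_j$ is the orthogonal projection of $\nu_{j-1}$, in the $\ell^2$ norm, onto the functions invariant under left multiplication by $H_j$.
Hence $\sum_j\|\nu_j-\nu_{j-1}\|^2\leq1$ over the stretch.
The numbers $\delta_B=\sum_{j\in B}\|\nu_j-\nu_{j-1}\|$ thus satisfy $\sum_B\delta_B\leq\sqrt{ML}$.

Let $H_B$ be the group generated by the $H_j$ with $j\in B$.
Let $\nu$ be the law just before $B$, and $\bar\nu$ its average over $H_B$.
For $j\in B$ we have $\|\nu-\nu_j\|\leq\delta_B$, so each element of $H_j$ moves $\nu$ by at most $2\delta_B$.
Every element of $H_B$ is a product of at most $k!$ such elements.
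Therefore $\|\nu_j-\bar\nu\|\leq(2\,k!+1)\delta_B$ for $j\in B$.

Join two replicas if they meet in $B$.
Then $H_B$ is the product of the symmetric groups of the connected components $\mathcal{K}$ of this graph.
Consequently, for any $\sigma$,
\[
\frac1{|H_B|}\sum_{h\in H_B}\sum_{j\in B}V_j(h\sigma)=\sum_{\mathcal{K}}\bar n_{\mathcal{K}}\sum_{a<b:\ \sigma(a),\sigma(b)\in\mathcal{K}}J_{ab}\leq n_BJ_* .
\]
Here $\bar n_{\mathcal{K}}\in[0,n_B]$ is the mean number of contacts in $B$ of a pair in $\mathcal{K}$.
The inequality follows by splitting into singletons the components whose inner sum is negative.
Replacing $\nu_j$ by $\bar\nu$ in each block, we see that the conditional mean of $\sum_jV_j(\sigma_j)$ over the stretch is at most $J_*\sum_Bn_B+CL\sqrt{ML}$, with $C=C(k,J)$.

This sum is bounded by $|J|ML$ in absolute value.
Hoeffding's lemma, applied to (\ref{eq:relabel}) one stretch at a time, gives
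\begin{equation}
\frac1t\,\E\log\langle e^{\eps tJ\cdot Q}\rangle\leq\Gamma_t(\eps J_*)+C\eps\sqrt{L/M}+C\eps^2ML,
\label{eq:hoeffding}
\end{equation}
where $\Gamma_t(\lambda)=t^{-1}\E\log\langle\exp(\lambda\sum_Bn_B)\rangle$, with the sum now over all blocks.

\emph{Step 3: coarse graining.}
Bound $e^{\lambda n_B}$ by the sum of the corresponding exponentials over all pairs.
Decompose according to the pair chosen in each block and the positions at multiples of $L$.
This produces at most $(k^2(2RL+1)^{kd})^{t/L}$ terms.
In each term, every block factorizes into one coupled pair and $k-2$ single paths.
By (\ref{eq:block}), the expected logarithm of the term is at most $t(kf+\Lambda_2(\lambda)+\lambda/L)$.
Hence (\ref{eq:max}) gives $\limsup_t\Gamma_t(\lambda)\leq\Lambda_2(\lambda)+o(1)$ as $L\to\infty$.

Since $\Gamma_t$ is convex and $\Gamma_t(0)=0$, we have $\Gamma_t(\eps J_*)\leq(\eps J_*/\lambda)\Gamma_t(\lambda)$ when $\eps J_*\leq\lambda$.
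Insert this in (\ref{eq:hoeffding}), divide by $\eps$, and let $t\to\infty$, $\eps\to0$, $M\to\infty$ and $L\to\infty$, in this order.
\end{pf}

\section{Results}
\label{sec:results}
Our main result identifies the overlaps that have no extensive cost.

\begin{theorem}
\label{thm:main}
Let $d\geq1$, $\beta>0$ and $k\geq2$.
\begin{enumerate}
\item The rate function satisfies $I_k(Q)=0$ if and only if $Q\in q_*\Pi_k$.
\item For every $J$, as $\eps\downarrow0$,
\[
\Lambda_k(\eps J)=\eps\,q_*\max_\pi J\cdot Q^\pi+o(\eps).
\]
For two replicas, $\Lambda_2(\eps)=0$ for all $\eps\leq0$, and $\Lambda_2'(0+)=q_*$.
\item If a closed set $\mathcal{A}$ is disjoint from $q_*\Pi_k$, then $\E\langle\mathbf{1}\{Q\in\mathcal{A}\}\rangle$ decays exponentially in $t$.
If an open set $\mathcal{A}$ meets $q_*\Pi_k$, then $\E\langle\mathbf{1}\{Q\in\mathcal{A}\}\rangle=e^{-o(t)}$.
\end{enumerate}
\end{theorem}

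For $k=2$ the polytope is the interval $[0,q_*]$.
By (ii) and convexity, the limiting mean overlap is $0$ under any repulsion, and tends to $q_*$ as an attraction is switched off.
For $k=3$ the polytope is defined by $q_{ab}\geq0$ and the three inequalities $q_{ab}+q_{ac}-q_{bc}\leq q_*$.
Thus $(q_{12},q_{13},q_{23})=(q_*/2,q_*/2,0)$ has no extensive cost although it violates ultrametricity, while $(2q_*/3,2q_*/3,0)$ is exponentially rare if $q_*>0$.

\begin{pf}
\emph{Step 1: $\Lambda_k(J)\geq q_*J_*$.}
Fix a partition $\pi$, an even $L$, and $e\neq0$ with $p(e)>0$.
During the first $4RLk$ steps, lead the replicas of the $i$th class to the site $4RLi\,e$ along a fixed path, stepping back and forth if necessary.
Afterwards require each replica to return to this site every $L$ steps.
Different classes then never meet again.
In the uncoupled measure restricted in this way, the replicas are independent chains of bridges.

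Let $f_L(\beta)=L^{-1}\E\log Z_L(0,0)$.
By (\ref{eq:ibp}), which applies equally to bridges, two bridges in the same potential have mean overlap $1-f_L'(\beta)/\beta$.
Jensen's inequality in the restricted measure gives
\[
kf+\Lambda_k(J)\geq kf_L+(1-f_L'/\beta)\,J\cdot Q^\pi .
\]
The convex functions $f_L$ converge to $f$ by Lemma \ref{lem:ldp}.
So $f_L'\to f'$ wherever $f$ is differentiable, and the claim holds at such points.
Both $f$ and $kf+\Lambda_k(J)$ are convex in $\beta$, hence continuous.
Approaching any $\beta$ from below through points of differentiability proves the claim in general.
This also shows that $0\leq q_*\leq1$.
For $\eps\leq0$ we obtain $\Lambda_2(\eps)\geq0$, and the opposite inequality is trivial.

\emph{Step 2: $\Lambda_2'(0+)\leq q_*$.}
Take $N$ and $r$ as in Lemma \ref{lem:pin}, and consider two replicas with coupling $0<\eps\leq1/r$.
Let $F_t(\beta,\eps)=t^{-1}\E\log\mathcal{Z}$.
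In this coupled system, by (\ref{eq:ibp}),
\begin{equation}
\partial_\eps F_t=\E q,\qquad\partial_\beta F_t=\frac\beta t\sum_j\E|\phi_j-m_j|^2 .
\end{equation}
For $2r<j\leq t-2r$ and $B=[j-r,j+r]$, we have
\[
\E|\phi_j-m_j|^2=\E|\phi_j-m_j^B|^2+D_j^B .
\]
Condition on $\omega$ and $Y_{j\pm r}$.
Without coupling, the two paths in $B$ would be independent bridges, with some distributions $\mu$ and $\mu'$ at time $j$.
The conditional variance of $\phi_j$ would then be
\[
2-|\mu|^2-|\mu'|^2\leq2-2\,\mu\cdot\mu',
\]
and $\mu\cdot\mu'$ would be the probability of a contact at time $j$.
The coupling multiplies the conditional law by a density between $e^{-2r\eps}$ and $e^{2r\eps}$.
It therefore changes the variance and the contact probability by at most $Cr\eps$.
Summing over $j$ and applying Lemma \ref{lem:pin}, we get
\begin{equation}
2\,\partial_\eps F_t+\frac1\beta\,\partial_\beta F_t\leq2+C\left(N^{-1/4}+r\eps+\frac rt\right).
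\label{eq:diffineq}
\end{equation}

Since $F_t$ is convex in each variable, we may replace the derivatives by backward difference quotients, with increments $\eps$ and $h\in(0,\beta)$.
We let $t\to\infty$ and use $0\leq\Lambda_2(\eps)\leq\eps$, which holds at every temperature:
\[
\frac{2\Lambda_2(\eps)}{\eps}+\frac{2f(\beta)-2f(\beta-h)-\eps}{\beta h}\leq2+C(N^{-1/4}+r\eps).
\]
Letting $\eps\to0$, then $h\to0$ and $N\to\infty$, gives $\Lambda_2'(0+)\leq q_*$.
Together with step 1 and Lemma \ref{lem:swap} for $\lambda\downarrow0$, this proves (ii).

\emph{Step 3: the zero set.}
By Lemma \ref{lem:ldp}, the set $\{I_k=0\}$ is nonempty, compact and convex, and $\Lambda_k(\eps J)/\eps=\max_Q(J\cdot Q-I_k(Q)/\eps)$.
A maximizer has $I_k\leq2\eps|J|$, so the maximizers accumulate in $\{I_k=0\}$ as $\eps\downarrow0$.
Hence $\Lambda_k(\eps J)/\eps$ tends to the support function of $\{I_k=0\}$.
By (ii) this is the support function of $q_*\Pi_k$, which proves (i).

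\emph{Step 4: the disorder average.}
Let $U_t=\log\langle\mathbf{1}\{Q\in\mathcal{A}\}\rangle$.
For each $t$, either $U_t$ is identically $-\infty$, or it is a difference of two variables obeying (\ref{eq:conc}).
In the second case the probability that $|U_t-\E U_t|>\kappa t$ is exponentially small, for each $\kappa>0$.
So the almost sure large deviation bounds also hold for $\E U_t$.

If $\mathcal{A}$ is closed and disjoint from $q_*\Pi_k$, choose $\kappa>0$ with $\inf_{\mathcal{A}}I_k>2\kappa$.
Then for large $t$ we have $U_t\leq-\kappa t$ outside an event of exponentially small probability, and $U_t\leq0$ always.
If $\mathcal{A}$ is open and meets $q_*\Pi_k$, then $\E U_t=-o(t)$, and $\E e^{U_t}\geq e^{\E U_t}$.
This proves (iii).
\end{pf}

Next, we check that the jump of the overlap is nonzero exactly in the localized phase.
For the simple random walk this is due to Li \etal\ \cite[Proposition 3.1]{LSWZ2026}.
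We include a proof for general $p$, since the walk of \cite{Ued2018} can stay in place.
Like theirs, it rests on a convexity argument of Junk \cite{Jun2020}.

\begin{proposition}
\label{prop:pos}
If $f(\beta)<\beta^2/2$, then $q_*\geq\underline{q}>0$.
Otherwise $q_*=0$.
\end{proposition}

\begin{pf}
Take $k=1$ and $1\leq j\leq t$.
Decompose $Z_{t+1}=\sum_zp(z)Z^{(z)}$ according to the step from time $j$ to time $j+1$.
Translating the potential after time $j$ shows that all $Z^{(z)}$ have the same law.
It is the law of $Z_t\sum_xm_j(x)e^{\beta\omega'_x}$, where $m_j(x)$ is the thermal probability of $x_j=x$ and $\omega'$ is an independent Gaussian layer.
By concavity of the logarithm,
\[
\E\log Z_{t+1}-\E\log Z_t\geq\E\log\sum_xm_j(x)e^{\beta\omega'_x}.
\]
For a probability vector $\mu$, let $\mu_s(x)$ be proportional to $\mu(x)e^{\sqrt s\,\omega'_x}$.
The $s$-derivative of $\E\log\sum_x\mu(x)e^{\sqrt s\,\omega'_x}$ is $(1-\E|\mu_s|^2)/2$.
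By Jensen's inequality,
\[
\E\mu_s(x)^2\leq\mu(x)^2\sum_y\mu(y)\,\E e^{2\sqrt s(\omega'_x-\omega'_y)}\leq e^{4s}\mu(x)^2 .
\]
Integrating over $s\in[0,\beta^2]$ and averaging over $j$, we find that the increment of $\E\log Z_t$ is at least $\beta^2/2-C_\beta\E\langle q\rangle$, with $C_\beta=(e^{4\beta^2}-1)/8$.
Where $f$ is differentiable, $\E\langle q\rangle\to\underline{q}$ by (\ref{eq:ibp}), and so $C_\beta\,\underline{q}\geq\beta^2/2-f$.
This extends to all $\beta$ by right continuity.

If $f(\beta)=\beta^2/2$, the bound $f(\beta-h)\leq(\beta-h)^2/2$ gives $f'(\beta-)\geq\beta$, so $q_*=0$.
\end{pf}

Finally, we return to uncoupled replicas and to the question studied in \cite{Ued2018}.

\begin{corollary}
\label{cor:RS}
For every $d\geq1$ and $\beta>0$ we have $\E\langle(q-\langle q\rangle)^2\rangle\to0$, and every weak limit of $P(q)$ is supported in $[\underline{q},q_*]$.
In particular, $P(q)\to\delta(q-q_*)$ for all but countably many $\beta$, and for $d\leq2$ no peak at $q=0$ survives at any temperature.
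\end{corollary}

\begin{pf}
Apply Lemma \ref{lem:pin} with $k=1$.
For $L>2r$, let $\hat m_j$ be the conditional mean of $\phi_j$ given $\omega$ and the positions at multiples of $L$.
If $2r<j\leq t-2r$ and $j$ is at distance at least $r$ from these multiples, then $\E|\hat m_j-m_j|^2\leq D_j^{[j-r,j+r]}$.
Hence
\[
t^{-1}\sum_j\E|\hat m_j-m_j|^2\leq C(N^{-1/4}+r/L+r/t).
\]
Given $\omega$ and these positions for two replicas, the blocks contribute independently to $q$.
Its conditional variance is thus at most $L/t$.
Its conditional mean $t^{-1}\sum_j\hat m^{(1)}_j\cdot\hat m^{(2)}_j$ differs from $\langle q\rangle=t^{-1}\sum_j|m_j|^2$ by at most $t^{-1}\sum_j(|\hat m^{(1)}_j-m_j|+|\hat m^{(2)}_j-m_j|)$.
Letting $t$, $L$ and $N$ tend to infinity in turn proves the first claim.

Now (\ref{eq:fisher}) with $\psi=\phi$ gives
\[
\E\Big(\sum_j\xi_j\Big)^2\leq t+\beta^2t^2\,\E\langle(q-\langle q\rangle)^2\rangle=o(t^2).
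\]
Also, $\phi\cdot m/t$ is the average of $q$ over the second replica, so $q-\phi\cdot m/t\to0$ in probability.
By (\ref{eq:score}), $q-1+\omega\cdot\phi/(\beta t)\to0$ in probability.
Since $\langle e^{\pm h\omega\cdot\phi}\rangle=Z_t(\beta\pm h)/Z_t(\beta)$, Markov's inequality confines $\omega\cdot\phi/t$ to any neighbourhood of $[f'(\beta-),f'(\beta+)]$ with probability tending to one.
This proves the claim about the support, and Proposition \ref{prop:pos} gives the last assertion.
\end{pf}

\section{Concluding remarks}
\label{sec:conclusion}
We have shown that $k$ replicas of a Gaussian directed polymer realize an overlap matrix without extensive cost exactly when it lies in $q_*\Pi_k$.
In the localized phase, and so at every temperature in $2+1$ dimensions, two uncoupled replicas have a single nonzero overlap, and zero coupling is the location of a first-order transition.
We close with three remarks.

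The first concerns the role of the dimension.
In Lemma \ref{lem:pin} it enters only through (\ref{eq:count}), which says that pinning once every $\ell$ steps costs an entropy of order $\log\ell$ per pin.
On a tree this entropy is of order $\ell$.
The logarithmic profile cannot overcome it, in agreement with the RSB found there \cite{DerSpo1988}.

The second concerns rates.
In the localized phase, the weight of $P(q)$ near $q=0$ tends to zero by Corollary \ref{cor:RS}, but more slowly than any exponential by Theorem \ref{thm:main}.
This is consistent with the power laws proposed in \cite{Mez1990,Par1990,Ued2018}.
Our estimates are too weak to prove them, and they do not determine the growth of the relative distance measured in \cite{Ued2018}.

The third concerns the hypotheses.
Theorem \ref{thm:main} does not need $f$ to be differentiable, and we have not proved that it is.
Differentiability, conjectured in \cite[Conjecture 6.1]{Com2017}, would remove the countable exceptional set from Corollary \ref{cor:RS}.
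The formula for $q_*$ relies on Gaussian integration by parts, and we do not know the corresponding identification for other distributions of the potential.

\section*{References}
\begin{thebibliography}{99}

\bibitem{HalZha1995} Halpin-Healy T and Zhang YC, 1995 {\it Phys. Rep.} {\bf 254} 215
\bibitem{MPV1987} M\'ezard M, Parisi G and Virasoro MA, 1987 {\it Spin glass theory and beyond} (Singapore: World Scientific)
\bibitem{DerSpo1988} Derrida B and Spohn H, 1988 {\it J. Stat. Phys.} {\bf 51} 817
\bibitem{Par1990} Parisi G, 1990 {\it J. Phys. France} {\bf 51} 1595
\bibitem{Mez1990} M\'ezard M, 1990 {\it J. Phys. France} {\bf 51} 1831
\bibitem{Muk1994} Mukherji S, 1994 {\it Phys. Rev. E} {\bf 50} R2407
\bibitem{Ued2018} Ueda M, 2018 Numerical calculation of overlap distribution of $(2+1)$-dimensional directed polymer in random media, arXiv:1812.05754
\bibitem{CarHu2002} Carmona P and Hu Y, 2002 {\it Probab. Theory Relat. Fields} {\bf 124} 431
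\bibitem{ComCra2013} Comets F and Cranston M, 2013 {\it Stoch. Process. Appl.} {\bf 123} 2446
\bibitem{Cha2019} Chatterjee S, 2019 {\it Commun. Math. Phys.} {\bf 370} 703
\bibitem{BatCha2020} Bates E and Chatterjee S, 2020 {\it Ann. Probab.} {\bf 48} 2755
\bibitem{Bat2021} Bates E, 2019 Full-path localization of directed polymers, arXiv:1910.12012
\bibitem{LSWZ2026} Li Z, Sun R, Wei R and Zhang H, 2026 Full-path overlap for directed polymers in strong disorder, arXiv:2612.47175
\bibitem{ParVir1989} Parisi G and Virasoro MA, 1989 {\it J. Phys. France} {\bf 50} 3317
\bibitem{Der1981} Derrida B, 1981 {\it Phys. Rev. B} {\bf 24} 2613
\bibitem{CSY2003} Comets F, Shiga T and Yoshida N, 2003 {\it Bernoulli} {\bf 9} 705
\bibitem{JunLac2025} Junk S and Lacoin H, 2025 Coincidence of critical points for directed polymers for general environments and random walks, arXiv:2502.04113
\bibitem{BLM2013} Boucheron S, Lugosi G and Massart P, 2013 {\it Concentration inequalities} (Oxford: Oxford University Press)
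\bibitem{DemZei1998} Dembo A and Zeitouni O, 1998 {\it Large deviations techniques and applications} 2nd edn (New York: Springer)
\bibitem{McBSpe1977} McBryan OA and Spencer T, 1977 {\it Commun. Math. Phys.} {\bf 53} 299
\bibitem{GroWak1990} Gr\"otschel M and Wakabayashi Y, 1990 {\it Math. Program.} {\bf 47} 367
\bibitem{KarMcG1959} Karlin S and McGregor J, 1959 {\it Pacific J. Math.} {\bf 9} 1141
\bibitem{Jun2020} Junk S, 2020 {\it J. Stat. Phys.} {\bf 181} 95
\bibitem{Com2017} Comets F, 2017 {\it Directed polymers in random environments} (Lecture Notes in Mathematics vol 2175) (Cham: Springer)

\end{thebibliography}

\end{document}
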